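\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CT}{\mathcal T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\allowdisplaybreaks

\begin{document}
\title[The isomorphism problem for $q$-Araki-Woods algebras]{On the isomorphism problem for $q$-deformed Araki-Woods von Neumann algebras}
\author{Claude}
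\date{Autonomous unpublished manuscript}
\keywords{$q$-commutation relations, free group factors, free transport}
\subjclass[2020]{Primary 46L10; Secondary 46L36, 46L54}

\begin{abstract}
Let $U_t=A^{it}$ act on a finite-dimensional real Hilbert space $\CH_\R$. The factor $\Gamma_q(\CH_\R,U_t)''$ is isomorphic to its free counterpart if $q^2\norm A\Tr A<1$. If $q\neq0$ and $\dim\CH_\R$ is large in terms of $q$ and $\norm A$, it is not isomorphic to any free Araki-Woods factor. For $q$-Gaussian factors with $d$ generators the transition occurs at $|q|$ of order $d^{-1/2}$.
\end{abstract}
\maketitle

\section{Introduction}

Hiai \cite{Hiai} associated a von Neumann algebra $\Gamma_q(\CH_\R,U_t)''$ and a state $\varphi$ on it with each $q\in(-1,1)$ and each orthogonal representation $(U_t)$ of $\R$ on a real Hilbert space $\CH_\R$. For $q=0$ these are Shlyakhtenko's free Araki-Woods factors \cite{Sh97}. For trivial $(U_t)$ they are the $q$-Gaussian algebras of Bo\.zejko and Speicher \cite{BS,BKS}, which at $q=0$ are free group factors. We ask whether $q$ changes the algebra when $\CH_\R$ is finite-dimensional.

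The first problem about these algebras was factoriality. Ricard \cite{Ri} solved it for trivial $(U_t)$. After \cite{Hiai,BM,SW}, Bikram, Mukherjee, Ricard and Wang \cite{BMRW} proved it in all dimensions at least three, and in dimension two when the parameter $\lambda$ of the representation is small. They also showed that the centralizer of $\varphi$ is an irreducible subfactor in the latter case and when the almost periodic part is large. Kumar, Skalski and Wasilewski \cite{KSW} settled the remaining case, using the conjugate variables of Miyagawa and Speicher \cite{MS}. The factors are now known to be full \cite{KW} and strongly solid \cite{Av,DP,DT,Is}, and the underlying $C^*$-algebras are simple \cite{AJW,KLW}.

All these properties hold for $q=0$ too, so the next question is whether the factors, and their centralizers, are the free ones. In finite dimension this is true for small $|q|$, by the free monotone transport of Guionnet and Shlyakhtenko \cite{GS} and its non-tracial version due to Nelson \cite{Ne}. These results rest on estimates of Dabrowski \cite{Da} that require $|q|\dim\CH_\R$ to be small. In infinite dimension the answer is negative for $q$-Gaussian algebras \cite{BCKW,Ca} and for many other representations \cite{DT}, and Ding and Yang \cite{DY} showed that the $q$-Gaussian factor then remembers $q$. Those proofs use the failure of the Akemann-Ostrand property, which does hold in finite dimension \cite{KSW}. The finite-dimensional problem beyond small $|q|$ is recorded as open in \cite{AJW,DY}.

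We show that both answers occur. To obtain isomorphisms, we write the derivative of the moments in $q$ as the action of an explicit vector field, and integrate a linear equation on the Fock space. Infinitesimal transport was used for convex potentials in \cite{DGS}; no convexity enters here. The condition $q^2d<1$ that appears is the one under which $\sum_n q^n(\text{projection onto degree }n)$ is Hilbert-Schmidt, familiar from \cite{Sh04,Da}.

The obstruction starts from the approximate relation $\frac1d\sum_jX_jX_iX_j\approx qX_i$ between $q$-Gaussian variables. Such averages also underlie \cite{BKS,Nou,BCKW,DY}. When $q^2d$ is large, we perturb the generators into an exact solution of a cubic relation. We then show that Popa's malleable deformation \cite{Po08} of a free group factor cannot move such a solution far from its unitary orbit, which is impossible. The key step is Lemma \ref{improve}. Our results are as follows.

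\medskip
\noindent\textbf{Theorem}: Let $2\leq d=\dim\CH_\R<\infty$, $U_t=A^{it}$ and $M_q=\Gamma_q(\CH_\R,U_t)''$.
\begin{enumerate}
\item If $q^2\norm A\Tr A<1$, then $M_q\cong M_0$ by a state-preserving isomorphism that identifies the underlying $C^*$-algebras. In particular, for trivial $(U_t)$, $M_q\cong L(\F_d)$ whenever $q^2d<1$.
\item For each $r<1$ there is a constant $K_r$ with the following property. If $(U_t)$ is trivial, $|q|\leq r$ and $q^2d\geq K_r$, then $M_q$ is not an interpolated free group factor.
\item If $q\neq0$ and $d\geq d_0(q,\norm A)$, then the centralizer $M_q^\varphi$ is not an interpolated free group factor, and $M_q$ is not isomorphic to any free Araki-Woods factor.
\end{enumerate}
\medskip

By (1) and (2), the order $d^{-1/2}$ is optimal for $q$-Gaussian factors. We do not determine the exact threshold; Remarks \ref{open1} and \ref{open2} list what is left open. The announced isomorphism of the free group factors with one another \cite{OA} is not used.

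\S\ref{prelim} fixes notation and recalls the results we quote. The technical work is in \S\ref{tech}: the vector field in \S\ref{field}, the cubic relation in \S\ref{cubic} and its rigidity in \S\ref{rigid}. Parts (1) and (2) are proved in \S\ref{main}, and part (3) in \S\ref{cent}.

\section{Preliminaries}\label{prelim}

Inner products are linear in the second variable, and $2\leq\dim\CH_\R<\infty$. We refer to \cite{BKS,Hiai} for the facts in \S\ref{cons}.

\subsection{Hiai's construction}\label{cons}
Let $\CH$ be the complexification of $\CH_\R$, with conjugation $e\mapsto\bar e$ and inner product $\langle e,f\rangle_U=\langle\frac2{1+A^{-1}}e,f\rangle$. Put $\Lambda=\norm A$. The spectrum of $A$, with multiplicities, is invariant under inversion.

Let $\CT=\bigoplus_{n\geq0}\CH^{\otimes n}$ be the algebraic tensor algebra, with unit $\Omega$. We write elementary tensors as words. Let $P_n=\sum_{\pi\in S_n}q^{\operatorname{inv}(\pi)}\pi$, and let $\CH_q^n$ be $\CH^{\otimes n}$ with the inner product $\langle\xi,\zeta\rangle_q=\langle\xi,P_n\zeta\rangle$. The Fock space is $\bigoplus_n\CH^n_q$, with number operator $N$. The reversal of words $\jmath$ commutes with $P_n$.

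For $e\in\CH$ put $W(e)=c_q(e)+c_q(\bar e)^*$, where $c_q$ denotes left creation. These operators generate the $C^*$-algebra $\Gamma_q(\CH_\R,U_t)$ and the von Neumann algebra $M_q$. The vacuum state $\varphi=\varphi_q$ is faithful on $M_q$. For $\xi\in\CT$, $W(\xi)$ is the unique polynomial in the generators with $W(\xi)\Omega=\xi$. We have $W(\xi)^*=W(S\xi)$, where $S(e_1\cdots e_n)=\bar e_n\cdots\bar e_1$. The modular group acts on $\CH^{\otimes n}$ by $U_{-t}^{\otimes n}$.

On $\CH^k_q$, the map $S$ is the product of an antiunitary and $(A^{-1/2})^{\otimes k}$. Hence the bilinear form $b_k(u,v)=\langle Su,v\rangle_q$ on $\CH_q^k$ satisfies
\begin{equation}\label{bk}
\norm{b_k}_{\rm op}\leq\Lambda^{k/2},\qquad \norm{b_k}_{\rm HS}=(\Tr A)^{k/2},\qquad b_1(e,f)=b_1(f,A^{-1}e).
\end{equation}

The vector $W(e_1)\cdots W(e_n)\Omega$ is a sum over the partitions of $\{1,\dots,n\}$ into chords and singletons. A partition contributes the word formed by its singletons. Its coefficient has a factor $b_1(e_i,e_j)$ for each chord $i<j$, a factor $q$ for each crossing, and a factor $q$ for each pair consisting of a chord and a singleton beneath it. We call this the \emph{chord expansion}.

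\subsection{Notations and some technical facts}\label{nota}
Fix $0<r<1$ and assume $|q|\leq r$. Unless stated otherwise, $C$ and the constants in $O(\cdot)$ depend only on $r$ and $\Lambda$, and not on the dimension.

The adjoint of the concatenation $\mathsf m:\CH^k_q\otimes\CH^l_q\to\CH^{k+l}_q$ is
\[
R_{k,l}(e_1\cdots e_{k+l})=\sum_{|J|=k}q^{\#\{(a,b)\in J\times J^c\,:\,a>b\}}\,e_J\otimes e_{J^c}.
\]
Thus $P_{k+l}=(P_k\otimes P_l)R_{k,l}$. The norm of $R_{k,l}$ is at most $C$, both for the deformed and for the undeformed inner products \cite{Bo,Nou}. These maps are coassociative, and we call their iterates \emph{splittings}. On $\CH^a_q\otimes\CH^b_q$ define
\[
\kappa_k=(1\otimes b_k\otimes1)(R_{a-k,k}\otimes R_{k,b-k}).
\]
Define $\tilde\kappa_k$ in the same way, with $b_k(u,\jmath v)$ in place of $b_k(u,v)$. Both have norm at most $C(\Tr A)^{k/2}$.

Grouping chords in the chord expansion gives the product formulas (see \cite{EP})
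\begin{align}
W(\xi)\zeta&=\sum_k\mathsf m\,\kappa_k(\xi\otimes\zeta),\label{two}\\
W(\xi_1)W(\xi_2)\xi_3&=\sum_{i,j,k}q^{k(n_2-i-j)}[\xi_1,\xi_2,\xi_3]_{i,j,k}.\label{three}
\end{align}
Here $\xi_a$ has degree $n_a$. To form the bracket, split $\xi_1,\xi_2,\xi_3$ into pieces of lengths $(\ast,k,i)$, $(i,\ast,j)$ and $(j,k,\ast)$. Contract the matching pieces by $b_i,b_j,b_k$, and concatenate the pieces marked $\ast$.

We use repeatedly that a contraction of two tensors with each other has Hilbert norm at most the product of their norms, times the operator norms of the forms used. For instance $\norm{\kappa_k(\xi\otimes\zeta)}\leq C\Lambda^{k/2}\norm\xi_q\norm\zeta_q$, which gives the inequality of Bo\.zejko \cite{Bo}
\begin{equation}\label{rd}
\norm{W(\xi)}\leq C(n+1)\Lambda^{n/2}\norm\xi_q,\qquad\xi\in\CH^n_q.
\end{equation}

\subsection{Free factors and their centralizers}\label{free}
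We quote four results.
\begin{enumerate}
\item[(F1)] The interpolated free group factors are the corners of $M_n(\C)\otimes L(\F_k)$ with $n\geq1$ and $k\in\{2,\infty\}$. This class is stable under amplification \cite{Dy94,Ra}.
\item[(F2)] The centralizer of the free quasi-free state on a free Araki-Woods factor is either abelian or isomorphic to $L(\F_k)$ with $2\leq k\leq\infty$ (\cite{Sh97,Dy97}; see \cite[\S5]{HSV}).
\item[(F3)] Let $\psi$ be a faithful normal state on a free Araki-Woods factor whose centralizer is a non-amenable factor. Then a corner of $\psi$ is unitarily conjugate to a multiple of a corner of the free quasi-free state \cite[Thm. 5.1]{HSV}. In particular, the two centralizers have isomorphic non-zero corners.
\item[(F4)] Let $F$ be a finite subset of a $\mathrm{II}_1$ factor and $\varepsilon>0$. There is a non-zero projection $e$, of arbitrarily small trace, with $\norm{exe-\tau(x)e}_2\leq\varepsilon\norm e_2$ for all $x\in F$ \cite[Appendix A.1]{Po94}.
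\end{enumerate}

\section{Technical Analysis}\label{tech}

\subsection{A vector field along the parameter}\label{field}

We first show that concatenation is bounded below, uniformly in the lengths. We use the identities
\begin{equation}\label{anti}
\sum_{k+l=n}(-1)^kq^{\binom k2}(\jmath\otimes1)R_{k,l}=0=\sum_{k+l=n}(-1)^lq^{\binom l2}(1\otimes\jmath)R_{k,l}\qquad(n\geq1)
\end{equation}
on $\CH^{\otimes n}$. In each sum, a subset $J$ contributes a permutation weighted by $\pm q^{\operatorname{inv}}$. Adding the element $1$ to $J$ (in the second sum, the element $n$) gives the same permutation with the opposite sign. This proves \eqref{anti}.

\begin{Lemma}\label{lower}
We have $\norm{P_n^{-1}}\leq C^n$ and $P_a\otimes P_b\leq CP_{a+b}$ for all $n,a,b$.
\end{Lemma}

\begin{proof}
All norms in this proof are undeformed. Put $B_k=(-1)^{k+1}q^{\binom k2}\jmath P_k^{-1}$. Multiplying the first identity in \eqref{anti} on the right by $P_n^{-1}$ gives
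\begin{equation}\label{renew}
P_n^{-1}=\sum_{k=1}^nB_k\otimes P_{n-k}^{-1}.
\end{equation}
For $n\geq2$, move the term $k=n$ to the left. This gives $\norm{P_n^{-1}}\leq(1-r)^{-1}\sum_{k=1}^{n-1}\norm{P_k^{-1}}\norm{P_{n-k}^{-1}}$. Comparison with the Catalan recursion proves the first claim.

Iterating \eqref{renew}, we see that $P_n^{-1}$ is the sum of $B_{n_1}\otimes\dots\otimes B_{n_p}$ over the compositions of $n$. Sort the compositions of $a+b$ by the block, if any, that straddles $a$:
\[
P_{a+b}^{-1}=P_a^{-1}\otimes P_b^{-1}+\sum_{i=1}^a\sum_{j=1}^bP_{a-i}^{-1}\otimes B_{i+j}\otimes P_{b-j}^{-1}.
\]
The operator $(P_{a-i}^{-1}\otimes1)P_a=(1\otimes P_i)R_{a-i,i}$ has norm at most $C^i$. Likewise $(1\otimes P_{b-j}^{-1})P_b$ has norm at most $C^j$. Hence
\[
\norm{P_{a+b}^{-1}(P_a\otimes P_b)}\leq1+\sum_{i,j\geq1}C^{i+j}r^{\binom{i+j}2}<\infty.
\]
This bounds the spectrum of $P_{a+b}^{-1/2}(P_a\otimes P_b)P_{a+b}^{-1/2}$.
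\end{proof}

In the rest of \S\ref{field} the parameter is called $s\in[-r,r]$, and constants may depend on $(\CH_\R,U_t)$. We equip $\CT$ with the product $\xi*_s\zeta=W(\xi)\zeta$. For a non-commutative polynomial $P$ in letters from $\CH$, let $\pi_sP\in\CT$ be its value at the generators, applied to $\Omega$. The map $\pi_s$ is bijective, is polynomial in $s$, and is the identity on top-degree terms. Define the difference quotient $\partial:\CT\to\CT\otimes\CH\otimes\CT$ by
\[
\partial\pi_s(e_1\cdots e_n)=\sum_a\pi_s(e_1\cdots e_{a-1})\otimes e_a\otimes\pi_s(e_{a+1}\cdots e_n).
\]
Let $\iota_a:\CH^n_s\to\CH_s^{a-1}\otimes\CH\otimes\CH_s^{n-a}$ be the identity map. By Lemma \ref{lower}, $\norm{\iota_a}\leq C$. The next formula is an operator form of the one in \cite[\S5]{MS}.

\begin{Lemma}\label{der}
On $\CH^{\otimes n}$ we have $\partial=\sum_{a=1}^n\sum_{l\geq0}(-1)^ls^{l(l+1)/2}\tilde\kappa_l\iota_a$, where $\tilde\kappa_l$ acts on the two outer factors.
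\end{Lemma}

\begin{proof}
Mark one singleton in the chord expansion, and let $k$ be the number of chords passing over it. Together with \eqref{two}, this gives $\sum_a\iota_a=\sum_ks^k\kappa_k\partial$.

By coassociativity, $\tilde\kappa_l\kappa_k$ is obtained from $\kappa_{k+l}$ on replacing $b_{k+l}(u,v)$ by $b_{k+l}(u,(1\otimes\jmath)R_{k,l}v)$. The second identity in \eqref{anti} now shows that $\sum_l(-1)^ls^{\binom l2}s^l\tilde\kappa_l$ is a left inverse of $\sum_ks^k\kappa_k$.
\end{proof}

A formal series in $\prod_n\CH^{\otimes n}$ can be $*_s$-multiplied by an element of $\CT$, since each component of the product is a finite sum.

\begin{Lemma}\label{gen}
Put $\rho=r\sqrt{\Tr A}$. Assume $\rho^2\Lambda<1$, and let $\sqrt\rho<\sigma<1$. There are linear maps $G_s:\CT\to\prod_n\CH^{\otimes n}$, with blocks continuous in $s$, such that:
\begin{enumerate}
\item[(i)] $G_s$ commutes with $S$, $G_s\Omega=0$, and $G_s\xi$ has no component along $\Omega$;
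\item[(ii)] $G_s(\xi*_s\zeta)=G_s\xi*_s\zeta+\xi*_sG_s\zeta-\frac d{ds}(\xi*_s\zeta)$ for $\xi,\zeta\in\CT$;
\item[(iii)] the block of $G_s$ from $\CH_s^n$ to $\CH_s^{n+j}$ has norm at most $C(n+1)\sigma^{|j|}$.
\end{enumerate}
Moreover, $\norm\xi_t\leq e^{Cn|s-t|}\norm\xi_s$ for $\xi\in\CH^{\otimes n}$.
\end{Lemma}

\begin{proof}
For a monomial $P=e_1\cdots e_n$ and a position $a$, put
\[
\psi_a(P)=\sum_\pi\cro_a(\pi)\,s^{\cro(\pi)-1}\prod_{(i<j)\in\pi}b_1(e_i,e_j).
\]
The sum is over pair partitions, $\cro$ counts crossings, and $\cro_a$ counts the crossings of the chord containing $a$. A crossing involves four positions, so $\sum_a\psi_a(P)=4\frac d{ds}\varphi_s(P)$.

For $e\in\CH$, define a formal series $F(e)$ by requiring $\varphi_s(F(e)Q)=\frac14\psi_1(eQ)$ for all polynomials $Q$. Then
\begin{equation}\label{insert}
\varphi_s(P'F(e)P'')=\tfrac14\psi_a(P'eP''),
\end{equation}
where $a$ is the position of $e$. Indeed, by \eqref{bk}, neither side changes when the first letter $f$ of $P'$ is removed and $A^{-1}f$ is appended to $P''$. Reflecting the pair partitions in \eqref{insert} gives $SF(e)=F(\bar e)$.

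Suppose the first position of $eQ$ is paired with the letter $e_a$ of $Q$. This chord is crossed exactly by the chords that join the two sides of $e_a$. Hence $\psi_1(eQ)$ is obtained from $\partial\pi_sQ$ by applying $b_1(e,\cdot)$ to the middle factor and $\sum_kks^{k-1}b_k$ to the outer factors. By Lemma \ref{der}, $F$ has components only in odd degrees. By \eqref{bk}, its component $F_m$ of degree $2m+1$ satisfies
\begin{equation}\label{Fm}
\norm{F_m}\leq C\sum_{k=1}^mkr^{k-1}(\Tr A)^{k/2}\rho^{m-k}\leq C(m+1)^2\rho^m.
\end{equation}

Let $D_s\xi$ be the image of $\partial\xi$ under $u\otimes e\otimes v\mapsto u*_sF(e)*_sv$, and put
\[
G_s=D_s-\Big(\frac d{ds}\pi_s\Big)\pi_s^{-1}.
\]
Summing \eqref{insert} over $a$ shows that $G_s\xi$ has no vacuum component. The rest of (i) is clear. The map $D_s$ is a derivation for $*_s$, so (ii) follows on differentiating $\pi_s(PQ)=\pi_sP*_s\pi_sQ$.

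Next we prove (iii) for $j\geq0$. Only $D_s$ contributes, because the second term of $G_s$ lowers the degree. Expand $D_s$ by Lemma \ref{der} and \eqref{three}. A term is indexed by $a$, $l$, $m$, the numbers $i,i'$ of contractions of $F_m$ with the two outer factors, and the number $k$ of contractions between the outer factors. It raises the degree by
\[
j=2(m-l-i-i'-k).
\]
Since $j\geq0$, at least one letter of $F_m$ is not contracted. So the weight in \eqref{three} is at most $r^k$, and the term has norm at most
\[
C\rho^l\rho^k\Lambda^{(i+i')/2}\norm{F_m}\leq C(m+1)^2\rho^{j/2}\rho^{2l+2k}(\rho\sqrt\Lambda)^{i+i'}.
\]
As $\rho\sqrt\Lambda<1$, the sum over $a,l,k,i,i'$ is at most $Cn(j+1)^2\rho^{j/2}\leq Cn\sigma^j$.

Finally, take the vacuum component in (ii) and use (i). This gives
\[
\tfrac d{ds}\langle\xi,\zeta\rangle_s=\langle G_s\xi,\zeta\rangle_s+\langle\xi,G_s\zeta\rangle_s.
\]
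For different degrees the left side vanishes. So the lowering blocks are, up to sign, the adjoints of the raising blocks, which completes (iii). For equal degrees, Gronwall's inequality gives the last assertion.
\end{proof}

\subsection{A cubic relation}\label{cubic}

In this subsection $d$ is the length of a tuple and $\eta=d^{-1/2}$. We write $[a_{ij}]$ for the operator matrix with row index $i$ and column index $j$. Estimates like (iii) below appear in \cite{Nou,BCKW,DY}.

\begin{Lemma}\label{avg}
Let $\CH_1,\dots,\CH_d\subset\CH$ be mutually orthogonal $S$-invariant subspaces of dimension at most two. Let $\nu\in\{1,2\}$, let $\xi_j=S\xi_j\in\CH_j^{\otimes\nu}$ satisfy $\norm{\xi_j}_q=1$, and put $x_j=W(\xi_j)$. Then:
\begin{enumerate}
\item[(i)] $\frac1d\sum_jx_j^2=1+W(\zeta)$, where $\zeta$ has degree at most $2\nu$ and $\norm\zeta_q\leq C\eta$;
\item[(ii)] $\frac1d\norm{[x_jx_i-q^{\nu^2}x_ix_j]}\leq C\eta$;
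\item[(iii)] the operator $\zeta\mapsto\frac1d\sum_jx_jW(\zeta)\xi_j$ on the Fock space is within $C\eta$ of $q^{\nu N}$ in norm.
\end{enumerate}
\end{Lemma}

\begin{proof}
On tensors of length at most four, the deformed and undeformed norms are uniformly equivalent. The vectors $(x_j^2-1)\Omega$ are bounded and mutually orthogonal, which gives (i).

For (iii), use \eqref{three}. The term with $k=\nu$ is $q^{\nu N}\zeta$. If $k<\nu$, the two copies of $\xi_j$ leave, after their mutual contraction, a tensor of positive length over $\CH_j$. The sum over $j$ of these tensors has norm at most $C\sqrt d$. Contracting it with $\zeta$ gives an operator of norm at most $C\sqrt d$, and there are boundedly many such terms.

For (ii), note that $x_jx_i=W(\xi_j\xi_i)$ when $i\neq j$, and that a diagonal matrix with bounded entries is negligible. So consider $[W(\xi_j\xi_i)]$. By \eqref{two}, it is a weighted sum over the choices of those legs of $\xi_j\xi_i$ that are contracted with the input. The other legs are free.

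Up to splittings, concatenations and bounded maps on at most four legs, each term is $\Theta'\otimes\Theta''\otimes1$. Here $\Theta'$ is a column $(\Theta'_i)_i$, where $\Theta_i'$ is $\xi_i$ viewed as an operator from its contracted legs to its free legs. Similarly, $\Theta''$ is a row $(\Theta''_j)_j$ built from the $\xi_j$. Both have norm at most $C\sqrt d$. If $\xi_i$ has a contracted leg, the $\Theta_i'$ have orthogonal initial spaces, so $\norm{\Theta'}\leq C$. If $\xi_j$ has a free leg, the $\Theta''_j$ have orthogonal ranges, so $\norm{\Theta''}\leq C$.

Thus every term is $O(\sqrt d)$, except the one in which $\xi_i$ is entirely free and $\xi_j$ is entirely contracted. The same holds for $[W(\xi_i\xi_j)]$. The exceptional term has weight $q^{\nu^2}$ in the first matrix and weight $1$ in the second, so it cancels.
\end{proof}

For the rest of \S\ref{cubic}, let $(U_t)$ be trivial on $\CH_\R=\R^d$, and assume $\eta\leq|q|$. Write $\tau=\varphi$, and let $X=(X_1,\dots,X_d)$ be the standard generators. Lemma \ref{avg} applies to $X$ with $\nu=1$.

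Let $\CA$ be the space of series $f=\sum_nW(f_n)$, $f_n\in\CH^n_q$, such that
\[
\norm f_\CA=\sum_n(n+1)^2\norm{f_n}_q<\infty.
\]
By \eqref{rd} and \eqref{two}, $\norm f\leq C\norm f_\CA$ and $\norm{fg}_\CA\leq C\norm f_\CA\norm g_\CA$.

Let $\CB$ be the Banach space of tuples $V\in\CA^d$ that transform like $X$ under the Bogoliubov action of $O(d)$. Its norm is $\norm V_\CB=\norm{V_i}_\CA$, which does not depend on $i$. Only odd degrees occur in $V$, and the part of degree one is $\ell(V)X$ for a scalar $\ell(V)$.

For any tuple put $|V|=(\frac1d\sum_i\norm{V_i}_2^2)^{1/2}$. We call $V$ \emph{orthogonal} if $\langle V_i,V_k\rangle=\delta_{ik}|V|^2$. By Schur's lemma, the homogeneous components of an element of $\CB$ are orthogonal tuples.

\begin{Lemma}\label{cross}
Let $V,V',V''$ be in the unit ball of $\CB$. Then:
\begin{enumerate}
\item[(i)] $\norm{(\frac1d\sum_jV_jV'_iV''_j)_i}_\CB\leq C|q|$;
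\item[(ii)] $\frac1d\norm{[V_jV'_i]}\leq C|q|$;
\item[(iii)] $\norm{\frac1d\sum_jV_j\xi V'_j}_2\leq C|q|\norm\xi_2+K\norm\xi_1$ for all $\xi\in M_q$, with some finite $K$ depending on $q,d,V,V'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $Z^1,\dots,Z^4$ be homogeneous tuples, and consider
\[
\omega=d^{-2}\sum_{i,j}\tau(Z^1_iZ^2_jZ^3_iZ^4_j).
\]
By \eqref{three}, $\omega$ is a sum over the numbers $k_{ab}$ of contractions between $Z^a$ and $Z^b$. These numbers are determined by those at any one tuple. So there are at most $(n+1)^2$ terms, where $n$ is the least of the four degrees. Each term is $d^{-2}q^{k_{13}k_{24}}$ times a complete contraction of splittings of four tensors of norms $\sqrt d\,|Z^a|$. It is therefore at most $C|q|^{k_{13}k_{24}}\prod_a|Z^a|$.

Suppose that $k_{24}=0$ and that $Z^2$ or $Z^4$ is orthogonal. Then we first sum over $j$, and use $\norm{\sum_jZ^2_j\otimes Z^4_j}=\sqrt d\,|Z^2||Z^4|$. This gains a factor $\eta\leq|q|$. The same holds for the pair $Z^1,Z^3$. Hence
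\begin{equation}\label{four}
|\omega|\leq C|q|(n+1)^2\prod_a|Z^a|,
\end{equation}
provided that each of the two pairs contains an orthogonal tuple. The condition on $Z^1,Z^3$ is not needed if the degrees force $k_{13}\geq1$.

For (i), take homogeneous tuples whose degrees, in increasing order, are $a\leq b\leq c$. The output has at most $a+b+1$ homogeneous components, each of degree at most $3c$. Each is estimated by \eqref{four} and duality. Since $(a+1)^2(a+b+1)(3c+1)^2\leq C(abc)^2$, summing over the degrees gives (i).

For (ii), take $V,V'$ homogeneous of degrees $a,b$, and apply \eqref{four} to $\tau(\zeta_i^*V_jV'_i\xi_j)$. The matrix changes degrees by at most $a+b$. So its norm, divided by $d$, is at most $C|q|a^2b^2|V||V'|$. Now sum over $a,b$.

For (iii), apply \eqref{four} to $\tau(\zeta^*V_j\xi V'_j)$, regarding $\zeta^*$ and $\xi$ as tuples with one non-zero entry. This gives the same bound as in (ii) on vectors $\xi$ of degree greater than $a+b$, since then $k_{13}\geq1$. The projection onto degrees at most $a+b$ has finite rank and range in $M_q$, so it is bounded from $L^1$ to $L^2$. Use this for finitely many pairs $(a,b)$. The sum over the remaining pairs can be made arbitrarily small in norm, by \eqref{rd}.
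\end{proof}

For $Y\in\CB$ put
\[
Q=\tfrac1d\sum_jY_j^2,\qquad \mathsf c(Y)_i=\tfrac1d\sum_jY_jY_iY_j,\qquad \mathsf n(Y)_i=\tfrac12(QY_i+Y_iQ).
\]

\begin{Proposition}\label{exact}
If $\eta/|q|$ is small enough in terms of $r$, there are a self-adjoint tuple $Y\in\CB$ and a real number $p$ such that
\[
\mathsf c(Y)=p\,\mathsf n(Y),\qquad\norm{Y-X}_\CB\leq C\eta/|q|,\qquad|p-q|\leq C\eta.
\]
\end{Proposition}

\begin{proof}
All norms of tuples are those of $\CB$. The cubic maps $\mathsf c$ and $\mathsf n$ come from trilinear maps of norms at most $C|q|$ and $C$, by Lemma \ref{cross}(i) and the algebra property of $\CA$. The error operators in Lemma \ref{avg} are equivariant and change degrees by at most two, so they are also $O(\eta)$ on $\CB$. In particular, $\mathsf c(X)=qX+O(\eta)$ and $\mathsf n(X)=X+O(\eta)$.

On a ball around $X$ whose radius depends only on $r$, we may thus define
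\[
p(Y)=\frac{\ell(\mathsf c(Y))}{\ell(\mathsf n(Y))},\qquad\Psi(Y)=\mathsf c(Y)-p(Y)\mathsf n(Y).
\]
The first and second derivatives of $p$ and $\Psi$ are bounded by $C|q|$. We have $p(X)=q+O(\eta)$ and $\Psi(X)=O(\eta)$, and $\Psi(Y)$ has no part of degree one. If $Y$ is self-adjoint, then $p(Y)$ is real and $\Psi(Y)$ is self-adjoint. Direct expansion gives
\begin{equation}\label{syz}
\sum_j[\Psi(Y)_j,Y_j]=0.
\end{equation}

We compute the derivative at $X$. For $V\in\CB$ put $a=\frac1d\sum_jV_jX_j$ and $b=\frac1d\sum_jX_jV_j$. By Lemma \ref{avg}, up to errors $O(\eta\norm V)$,
\begin{align*}
(D\mathsf c_XV)_i&=q^NV_i+qaX_i+qX_ib,\\
(D\mathsf n_XV)_i&=V_i+\tfrac12\big((a+b)X_i+X_i(a+b)\big).
\end{align*}
Put $\chi(V)=a-b$, and let $\Pi$ remove the part of degree one. Since $\Psi=\Pi\Psi$ and $\Pi\mathsf n(X)=O(\eta)$, we get
\begin{equation}\label{lin}
D\Psi_XV=\Pi\Big((q^N-q)V+\tfrac q2\big([\chi(V),X_i]\big)_i\Big)+O(\eta\norm V).
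\end{equation}

Given a self-adjoint $Y$ in the ball, put $V=(q-q^N)^{-1}\Psi(Y)$. Only odd degrees $n\geq3$ occur, and for these $|q-q^n|\geq(1-r^2)|q|$. So $V$ is self-adjoint and $\norm V\leq C\norm{\Psi(Y)}/|q|$.

We claim that $\chi(V)$ is small. Write $\chi=\chi_++\chi_-$, where $\chi_\pm$ changes the degree by $\pm1$. The map $\chi_+$ consists of creation terms. Since $\norm{\sum_je_j\otimes V_j}=\sqrt d\,|V|$ for the standard basis $(e_j)$, it has norm at most $C\eta$ from $\CB$ to $\CA$. By \eqref{syz},
\[
\chi(\Psi(Y))=\tfrac1d\sum_j[\Psi(Y)_j,X_j-Y_j],
\]
which has norm at most $C\norm{Y-X}\norm{\Psi(Y)}$ in $\CA$. Finally, $\chi_-(V)=(q-q^{N+1})^{-1}\chi_-(\Psi(Y))$. Together these facts give
\[
|q|\,\norm{\chi(V)}_\CA\leq C(\eta+\norm{Y-X})\norm{\Psi(Y)}.
\]
If $Y+V$ is also in the ball, Taylor's formula and \eqref{lin} now yield
\[
\norm{\Psi(Y+V)}\leq C\big(\eta/|q|+\norm{Y-X}+\norm V\big)\norm{\Psi(Y)}.
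\]

Start from $Y=X$ and iterate $Y\mapsto Y+V$. If $\eta/|q|$ is small, induction shows that $\norm{\Psi(Y)}$ is at least halved at each step, and that all iterates stay within $C\eta/|q|$ of $X$. Their limit $Y$ and $p=p(Y)$ have the required properties.
\end{proof}

\subsection{Rigidity of the cubic relation}\label{rigid}

In this subsection all constants are absolute. For self-adjoint tuples $a,b$ in a tracial von Neumann algebra, put
\[
\norm a_2^2=\sum_j\norm{a_j}_2^2,\qquad Q_a=\sum_ja_j^2,\qquad T_{a,b}\xi=\sum_ja_j\xi b_j.
\]
The operator $T_{a,b}$ is self-adjoint on $L^2$. For real $p$ with $0<|p|\leq1$, put
\[
\Phi(a)_i=\sum_ja_ja_ia_j-\tfrac p2(Q_aa_i+a_iQ_a).
\]
Let $\gamma>0$ be small and $K\geq1$. A finite self-adjoint tuple $y$ in a $\mathrm{II}_1$ factor $M$ is a \emph{$(\gamma,p,K)$-system for $M$} if
\begin{enumerate}
\item[(a)] $\norm{Q_y-1}\leq\gamma$;
\item[(b)] $\norm{[y_jy_i-py_iy_j]}\leq\gamma|p|$;
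\item[(c)] $\norm{T_{y,y}\xi}_2\leq\gamma|p|\norm\xi_2+K\norm\xi_1$ for all $\xi\in M$;
\item[(d)] $\norm{\Phi(y)}_2\leq\gamma^3|p|^3/K$.
\end{enumerate}
We fix such a system and put $\varepsilon=\gamma^2p^2/K$. Then (d) reads $\norm{\Phi(y)}_2\leq\gamma|p|\varepsilon$.

\begin{Lemma}\label{coarse}
On the coarse bimodule $L^2(M)\otimes L^2(M)$, the operator $T_{y,y}$ has norm at most $\gamma|p|$. In particular, $M$ is not amenable.
\end{Lemma}

\begin{proof}
For $\zeta=\sum_ka_k\otimes b_k$ in $M\odot M$ and a projection $e$, put $\zeta_e=\tau(e)^{-1/2}\sum_ka_keb_k$. Then $T_{y,y}(\zeta_e)=(T_{y,y}\zeta)_e$. By (F4), we can choose $e$ so that $\norm{\zeta_e}_2\to\norm\zeta$, $\norm{(T_{y,y}\zeta)_e}_2\to\norm{T_{y,y}\zeta}$ and $\norm{\zeta_e}_1\to0$. Now apply (c).

If $M$ were amenable, $L^2(M)$ would be weakly contained in the coarse bimodule. This would give $1-\gamma\leq\langle1,T_{y,y}1\rangle\leq\gamma$, which is false.
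\end{proof}

The next lemma says that a nearby copy of $y$, once it is optimally conjugated, is much closer to $M$ than was assumed.

\begin{Lemma}\label{improve}
Let $M\subset\widetilde M$ be an inclusion of $\mathrm{II}_1$ factors, with conditional expectation $E$. Assume that $L^2(\widetilde M)\ominus L^2(M)$ is contained in a multiple of the coarse $M$-bimodule. Let $z=\theta(y)$, where $\theta\in\operatorname{Aut}(\widetilde M)$. Suppose that $\norm{z-y}_2\leq\varepsilon$ and that
\begin{equation}\label{opt}
\norm{z-y}_2^2\leq\norm{uzu^*-y}_2^2+2\gamma^2\varepsilon^2\quad\text{for all unitaries }u\in\widetilde M.
\end{equation}
If $\gamma$ is smaller than an absolute constant, then $\norm{z-E(z)}_2\leq C\gamma\varepsilon$.
\end{Lemma}

\begin{proof}
Put $\delta=z-y$, $g=\sum_jz_jy_j$ and $h=Q_\delta=Q_z+Q_y-g-g^*$. Then $\norm g$ and $\norm h$ are at most $C$, and $\norm h_1\leq\varepsilon^2$.

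\smallskip\noindent\emph{Step 1: the mixed operators.} We claim that for $a,b\in\{y,z\}$ and $\xi\in\widetilde M$,
\begin{equation}\label{sse}
\norm{T_{a,b}\xi}_2\leq2\gamma|p|\norm\xi_2+K\norm\xi_1.
\end{equation}
For $a=b=y$, apply (c) to $E\xi$ and Lemma \ref{coarse} to $\xi-E\xi$. The case $a=b=z$ follows by applying $\theta$. For the mixed case, write $\xi=|\xi^*|^{1/2}v|\xi|^{1/2}$ with $v$ a partial isometry, and decompose a test vector $\zeta$ in the same way. The Cauchy-Schwarz inequality gives
\[
|\langle\zeta,T_{a,b}\xi\rangle|^2\leq\langle|\zeta^*|,T_{a,a}|\xi^*|\rangle\,\langle|\zeta|,T_{b,b}|\xi|\rangle,
\]
and \eqref{sse} follows.

Now let $\norm\xi_2=1$ and $L=K/(\gamma|p|)$. Spectral truncation gives $\xi=\xi'+\xi''$ with $\norm{\xi'}\leq L$, $\norm{\xi''}_2\leq1$ and $\norm{\xi''}_1\leq1/L$. We have $\norm{T_{\delta,y}\xi'}_2\leq2\varepsilon L=2\gamma|p|$. By \eqref{sse}, $\norm{T_{\delta,y}\xi''}_2\leq6\gamma|p|$. Hence, on $L^2(\widetilde M)$,
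\begin{equation}\label{close}
\norm{T_{z,y}-T_{y,y}}\leq8\gamma|p|.
\end{equation}

\smallskip\noindent\emph{Step 2: $g$ is almost self-adjoint and almost bounded below by $-\frac12$.} For a unitary $u=1+x$, condition \eqref{opt} says that
\[
2\operatorname{Re}\tau(gx)+\langle x,T_{y,z}x\rangle\leq\gamma^2\varepsilon^2.
\]
First take $u=e^{tv}$ with $v=g^*-g$. The left side is $t\norm v_2^2+O(t^2\norm v_2^2)$. Choosing a small absolute constant $t>0$, we get
\begin{equation}\label{sa}
\norm{g-g^*}_2\leq C\gamma\varepsilon.
\end{equation}
Next let $e$ be the spectral projection of $g+g^*$ for $(-\infty,-1)$. Then $\tau(e)\leq\tau(he)\leq\varepsilon^2$. Take $u=1-2e$. By \eqref{sse}, the left side is at least $2\tau(e)-4(2\gamma+K\varepsilon)\tau(e)\geq\tau(e)$. Hence
\begin{equation}\label{neg}
\tau(e)\leq\gamma^2\varepsilon^2.
\end{equation}

\smallskip\noindent\emph{Step 3: comparing the two relations.} Errors are now measured in the $2$-norm of tuples. Put $a=\sum_jz_j\delta_j$ and $b=\sum_j\delta_jy_j$. Then $a+b=Q_z-Q_y$ and $a-b=h-(g-g^*)$. We have the identities
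\begin{align*}
\sum_j(z_jz_iz_j-y_jy_iy_j)&=T_{z,y}\delta_i+\sum_jz_jz_i\delta_j+\sum_j\delta_jy_iy_j,\\
Q_zz_i-Q_yy_i&=Q_z\delta_i+(a+b)y_i,\\
z_iQ_z-y_iQ_y&=\delta_iQ_y+z_i(a+b).
\end{align*}
By (b) for $z$ and for $y$, the last two sums in the first line equal $pz_ia$ and $pby_i$, up to $O(\gamma|p|\varepsilon)$. Using (a) as well, we obtain
\[
\Phi(z)_i-\Phi(y)_i=T_{z,y}\delta_i-p\delta_i+\tfrac p2\big(z_i(a-b)-(a-b)y_i\big)+O(\gamma|p|\varepsilon).
\]
The left side is $O(\gamma|p|\varepsilon)$ by (d). So \eqref{close} and \eqref{sa} give
\begin{equation}\label{key}
p\delta_i-T_{y,y}\delta_i=\tfrac p2(z_ih-hy_i)+O(\gamma|p|\varepsilon).
\end{equation}

\smallskip\noindent\emph{Step 4: $h$ is small.} The left side of \eqref{key} is self-adjoint. Put $w=z+y$. Subtracting the adjoint of \eqref{key} gives $\sum_i\norm{[w_i,h]}_2^2\leq C\gamma^2\varepsilon^2$. On the other hand, $Q_w=Q_z+Q_y+g+g^*\geq\frac12-Ce$. By \eqref{sse},
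\begin{align*}
\tfrac12\sum_i\norm{[w_i,h]}_2^2&=\tau(Q_wh^2)-\langle h,T_{w,w}h\rangle\\
&\geq\tfrac12\norm h_2^2-C\tau(e)-4\norm h_2\big(2\gamma\norm h_2+K\varepsilon^2\big).
\end{align*}
Since $K\varepsilon^2\leq\gamma^2\varepsilon$, it follows from \eqref{neg} that $\norm h_2\leq C\gamma\varepsilon$.

Thus \eqref{key} reduces to $p\delta-T_{y,y}\delta=O(\gamma|p|\varepsilon)$. Apply $1-E$, which commutes with $T_{y,y}$. By Lemma \ref{coarse}, $\norm{T_{y,y}(1-E)\delta}_2\leq\gamma|p|\varepsilon$. Therefore $\norm{(1-E)z}_2=\norm{(1-E)\delta}_2\leq C\gamma\varepsilon$.
\end{proof}

We combine this with Popa's s-malleable deformation and his transversality argument \cite{Po08}.

\begin{Proposition}\label{crit}
There is an absolute constant $\gamma_0>0$ such that no interpolated free group factor has a $(\gamma_0,p,K)$-system, for any $p$ and $K$.
\end{Proposition}

\begin{proof}
Suppose that $y$ is a $(\gamma,p,K)$-system for $M=f(M_n(\C)\otimes L)f$, where $L$ is generated by a free semicircular family $(s_k)$ and $f$ is a projection; see (F1). Let $(s'_k)$ be a free copy of $(s_k)$. On $\mathcal N=M_n(\C)\otimes(L*L)$, let $\alpha_t$ rotate each pair $(s_k,s'_k)$ by the angle $\pi t/2$. Let $\beta$ fix $s_k$ and change the sign of $s'_k$. Then $\beta\alpha_t=\alpha_{-t}\beta$.

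Put $\widetilde M=f\mathcal Nf$. The automorphism $\beta$ preserves $\widetilde M$ and fixes $M$ pointwise. By freeness, $M\subset\widetilde M$ satisfies the hypothesis of Lemma \ref{improve}.

Let $\CG_t$ be the set of restrictions to $\widetilde M$ of the automorphisms $\operatorname{Ad}(u)\alpha_t$, where $u\in\mathcal N$ is unitary and $u\alpha_t(f)u^*=f$. Put
\[
\omega(t)=\inf_{\theta\in\CG_t}\norm{\theta(y)-y}_2.
\]
As $t\to0$ we can choose $u\to1$ in $2$-norm, so $\omega(t)\to0$.

Suppose that $\omega(t)<\varepsilon$. The set $\CG_t$ is stable under composition with inner automorphisms. So we can choose $\theta\in\CG_t$ such that $z=\theta(y)$ satisfies the hypotheses of Lemma \ref{improve}. We have $\beta\theta\beta\in\CG_{-t}$, and hence $(\beta\theta\beta)^{-1}\theta\in\CG_{2t}$. Therefore
\[
\omega(2t)\leq\norm{z-\beta(z)}_2\leq2\norm{z-E(z)}_2\leq2C\gamma\varepsilon<\varepsilon,
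\]
provided $\gamma$ is small enough. Starting from $t=2^{-m}$ with $m$ large, we conclude that $\omega(1)<\varepsilon<1$.

However, $\alpha_1(L)$ is free from $L$. So for $\theta\in\CG_1$, the $\theta(M)$-$M$ bimodule $L^2(\widetilde M)$ is contained in a multiple of the coarse one. By Lemma \ref{coarse},
\[
\norm{\theta(y)-y}_2^2=2\tau(Q_y)-2\langle1,T_{\theta(y),y}1\rangle\geq2-4\gamma\geq1.
\]
This is a contradiction.
\end{proof}

\section{Isomorphism and Non-isomorphism}\label{main}

We first integrate the vector field of \S\ref{field}, using Ovsyannikov's method of a decreasing scale of norms.

\begin{Theorem}\label{iso}
If $q^2\norm A\Tr A<1$, there is a state-preserving isomorphism $\Gamma_q(\CH_\R,U_t)\cong\Gamma_0(\CH_\R,U_t)$ of $C^*$-algebras. It extends to an isomorphism $M_q\cong M_0$.
\end{Theorem}

\begin{proof}
We may assume $q\neq0$. Apply Lemma \ref{gen} with $r=|q|$ and $\sqrt\rho<\sigma<\Lambda^{-1/4}$. Choose $u_0,u_1$ with $\frac14\log\Lambda<u_0<u_1<-\log\sigma$. For formal series put
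\[
\norm\xi_{u,s}=\sum_ne^{un}\norm{\xi_n}_s.
\]
For exponents in $[u_0,u_1]$, formula \eqref{two} and Lemma \ref{gen} give
\begin{gather}
\norm{\xi*_s\zeta}_{u,s}\leq C\norm\xi_{u,s}\norm\zeta_{u,s},\label{alg}\\
\norm{G_s\xi}_{u-\delta,s}\leq C\delta^{-1}\norm\xi_{u,s},\qquad\norm\xi_{u-C|s-t|,t}\leq\norm\xi_{u,s}.\label{scale}
\end{gather}
For \eqref{alg} we used that $\sum_ke^{-2u_0k}\Lambda^{k/2}<\infty$.

Write $W_s$ for the Wick map with parameter $s$. If $\xi=S\xi\in\CT$, then faithfulness of $\varphi_s$ and \eqref{alg} give
\begin{equation}\label{cstar}
\norm{W_s(\xi)}=\lim_n\varphi_s\big(W_s(\xi)^{2n}\big)^{1/2n}\leq C\norm\xi_{u_0,s}.
\end{equation}
So $W_s$ extends continuously to the $S$-fixed series of finite norm, and linearly to their complex span. It takes values in $\Gamma_s(\CH_\R,U_t)$, and $W_s(\xi)W_s(\zeta)\Omega=\xi*_s\zeta$.

Fix $\delta=(u_1-u_0)/10$, and consider the series of oriented integrals
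\[
V_{s,t}=\sum_{k\geq0}(-1)^k\int_t^s\!\int_t^{s_1}\!\cdots\!\int_t^{s_{k-1}}G_{s_1}\cdots G_{s_k}\,ds_k\cdots ds_1.
\]
In the $k$-th term, lower the exponent by $\delta/2k$ at each factor $G$. The changes of norm between consecutive times cost $C|s-t|$ in total, which we take to be at most $\delta/2$. By \eqref{scale}, this term has norm at most $(2Ck|s-t|/\delta)^k/k!$ from $\norm\cdot_{u,t}$ to $\norm\cdot_{u-\delta,s}$.

Hence there is $\delta_1>0$, independent of $t$, such that the series converges between these norms when $|s-t|\leq\delta_1$. It solves $\frac d{ds}V_{s,t}=-G_sV_{s,t}$ with $V_{t,t}=1$. The same estimate, applied to the iterated integral equation, shows that a solution which is bounded in $\norm\cdot_{u,s}$ for some $u\geq u_0+\delta$ is determined by its initial value. In particular, $V_{s,t}V_{t,s}=1$ on $\CT$. By Lemma \ref{gen}(i), $V_{s,t}$ fixes $\Omega$, preserves vacuum components, and maps $S$-fixed series to $S$-fixed series.

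By Lemma \ref{gen}(ii), \eqref{alg} and \eqref{scale}, the bilinear map $*_s$ is differentiable in $s$ on our scale, with an arbitrarily small loss in the exponent. Moreover, (ii) extends to the scale by density. For $\xi,\zeta\in\CT$, the function
\[
w(s)=V_{s,t}(\xi*_t\zeta)-V_{s,t}\xi*_sV_{s,t}\zeta
\]
therefore satisfies $w'=-G_sw$ and $w(t)=0$. So $w=0$.

It follows that $W_t(\xi)\mapsto W_s(V_{s,t}\xi)$ is a state-preserving $*$-homomorphism on polynomials. Both states are faithful, so it extends to an embedding $\Gamma_t(\CH_\R,U_t)\to\Gamma_s(\CH_\R,U_t)$ and to a normal embedding $M_t\to M_s$.

For surjectivity, let $e\in\CH_\R$. The truncations $\xi^{(n)}$ of $V_{t,s}e$ are $S$-fixed elements of $\CT$, and $V_{s,t}\xi^{(n)}\to e$ in $\norm\cdot_{u_0,s}$. By \eqref{cstar}, $W_s(e)$ lies in the range of the $C^*$-embedding. So both embeddings are onto. Finitely many steps of length at most $\delta_1$ join $0$ to $q$.
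\end{proof}

\begin{Theorem}\label{noniso}
For every $r<1$ there is a constant $K_r$ with the following property. If $|q|\leq r$ and $q^2d\geq K_r$, then the $q$-Gaussian factor with $d$ generators is not an interpolated free group factor.
\end{Theorem}

\begin{proof}
For large $K_r$, the ratio $\eta/|q|\leq K_r^{-1/2}$ is as small as we wish. Take $Y$ and $p$ from Proposition \ref{exact}, and put $y=\eta Y$ and $V=Y-X$. Then $|q|/2\leq|p|\leq1$ and $\Phi(y)=0$. So (d) holds for every $K$.

By Lemma \ref{avg}(i) and the algebra property of $\CA$, $\norm{Q_y-1}\leq C\eta/|q|$.

By Lemma \ref{cross}(ii), $\frac1d\norm{[Y_jY_i-X_jX_i]}\leq C|q|\norm V_\CB\leq C\eta$. Factoring a matrix as a column times a row gives $\frac1d\norm{[pY_iY_j-qX_iX_j]}\leq C\eta$. With Lemma \ref{avg}(ii), we obtain $\norm{[y_jy_i-py_iy_j]}\leq C\eta$.

Finally,
\[
T_{y,y}=\tfrac1d\big(T_{X,X}+T_{V,Y}+T_{X,V}\big).
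\]
The first term is within $C\eta$ of $q^N$. In turn, $q^N$ is a norm limit of its restrictions to bounded degrees, and these are bounded from $L^1$ to $L^2$. Apply Lemma \ref{cross}(iii) to the other two terms. We get $\norm{T_{y,y}\xi}_2\leq C\eta\norm\xi_2+K\norm\xi_1$ for some finite $K\geq1$.

So $y$ is a $(\gamma_0,p,K)$-system once $K_r$ is large enough, and Proposition \ref{crit} applies.
\end{proof}

\begin{Remark}\label{open1}
\leavevmode
\begin{enumerate}
\item The $q$-Gaussian factor with $d$ generators is $L(\F_d)$ for $|q|<d^{-1/2}$, and it is not a free group factor for $K_{1/2}^{1/2}\,d^{-1/2}\leq|q|\leq\frac12$. We do not decide the window $1\leq q^2d<K_r$. Our bound for $K_r$ also tends to infinity as $r\to1$, so the limit $|q|\to1$ at fixed $d$ is not covered.
\item In dimension two, with $A$ having eigenvalues $\lambda^{\pm1}$ and $0<\lambda<1$, Theorem \ref{iso} applies when $|q|<\lambda/\sqrt{1+\lambda^2}$. In that range $M_q$ is Shlyakhtenko's type $\mathrm{III}_\lambda$ factor and $M_q^\varphi\cong L(\F_\infty)$.
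\item The $q$-Gaussian variables have Lipschitz conjugate variables for all $q$ \cite{MS}. Theorem \ref{noniso} shows that this regularity does not force a tuple to generate a free group factor.
\end{enumerate}
\end{Remark}

\section{The Centralizer}\label{cent}

For general $(U_t)$ there is too little symmetry for Proposition \ref{exact}. We use an approximate solution inside the centralizer instead, which condition (d) permits. Recall that $M_q^\varphi$ is a $\mathrm{II}_1$ factor when $2\leq\dim\CH_\R<\infty$ \cite{KSW}.

\begin{Theorem}\label{typeIII}
For every $q\neq0$ and $\Lambda\geq1$ there is $d_0$ with the following property. If $\norm A\leq\Lambda$ and $d_0\leq\dim\CH_\R<\infty$, then $M_q^\varphi$ is not an interpolated free group factor, and $M_q$ is not isomorphic to any free Araki-Woods factor.
\end{Theorem}

\begin{proof}
Let $d=\lfloor\frac12\dim\CH_\R\rfloor$ and $\eta=d^{-1/2}$. Choose $d$ mutually orthogonal invariant planes in $\CH_\R$, with complexifications $\CH_j$. Pick an eigenvector $e_j\in\CH_j$ of $A$, and put
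\[
\xi_j=\bar e_je_j/\norm{\bar e_je_j}_q,\qquad y_j=\eta W(\xi_j),\qquad p=q^4.
\]
Each $y_j$ is a self-adjoint element of $M_q^\varphi$. By Lemma \ref{avg} with $\nu=2$ and by \eqref{rd}, the left sides of (a) and (b) are at most $C\eta$. Since
\[
\Phi(y)_i=\sum_j(y_jy_i-py_iy_j)y_j+\tfrac p2[y_i,Q_y-1],
\]
we also have $\norm{\Phi(y)}_2\leq C\eta$.

Let $x\in M_q^\varphi$, and let $x_n$ be its component of degree $n$, which again lies in $M_q^\varphi$. By \eqref{rd},
\[
\norm{x_n}_2^2=\varphi(x_n^*x)\leq C(n+1)\Lambda^{n/2}\norm{x_n}_2\norm x_1.
\]
Choose $n_0$ with $q^{2n_0}\leq\gamma_0p/2$. Lemma \ref{avg}(iii) gives
\[
\norm{T_{y,y}x}_2\leq(C\eta+\gamma_0p/2)\norm x_2+K\norm x_1,\qquad K=1+C\sum_{n<n_0}(n+1)\Lambda^{n/2}.
\]
The constant $K$ does not depend on $d$. So for large $d$ the tuple $y$ is a $(\gamma_0,p,K)$-system for $M_q^\varphi$. Proposition \ref{crit} proves the first assertion.

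By Lemma \ref{coarse}, $M_q^\varphi$ is not amenable. Suppose that $M_q$ were isomorphic to a free Araki-Woods factor. By (F3), a corner of $M_q^\varphi$ would be isomorphic to a corner of the centralizer of the free quasi-free state. By (F2) and (F1), $M_q^\varphi$ would then be an interpolated free group factor, which we have just excluded.
\end{proof}

\begin{Remark}\label{open2}
For non-trivial $(U_t)$, we do not claim that the dependence of $d_0$ on $q$, or its dependence on $\norm A$, is optimal. Also, condition (c) concerns the whole factor. Our arguments therefore exclude isomorphisms with the free factors, but not embeddings into them.
\end{Remark}

\end{document}
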